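\documentclass[12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amssymb,hyperref}

\title[Integrable Lagrangians]{Integrable Second-Order Lagrangians, Plane Quartics and the Ceresa Cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}[section]
\newtheorem*{thmCer}{Theorem~\ref{ceresa}}
\newtheorem*{thmStr}{Theorem~\ref{structure}}
\newtheorem*{thmCla}{Theorem~\ref{classification}}
\newtheorem*{thmHig}{Theorem~\ref{higher}}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\begin{abstract}
We classify the Lagrangians $\int f(\Hess u)\,dx$ whose Euler--Lagrange equation has irreducible symbol and is integrable by hydrodynamic reductions.

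In three variables the symbol is a plane quartic. Apart from those equivalent to quadratic ones, the germs of integrable densities correspond bijectively to irreducible plane quartics. Under analytic continuation they form exactly 21 classes, distinguished by the singularities of the curve. The generic density is the Abel--Jacobi integral of the Ceresa cycle of a curve of genus three, and its branch locus is the generic integrable Hessian equation.

In four or more variables, an integrable density whose symbol is irreducible and not a cone is equivalent to a quadratic one.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Integrable equations in three or more independent variables are scarce, and only in a few natural classes are all of them known. The standard test is the method of hydrodynamic reductions \cite{GT,FK}, which asks for many exact solutions made of interacting plane waves. Where the test has been carried to the end, the answer has been a classical geometric object.

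For Hessian equations $F(\Hess u)=0$ in three variables, Ferapontov, Hadjikos and Khusnutdinova \cite{FHK} found a 21-dimensional family with an open $Sp(6)$ orbit. Smith \cite{Smith} showed that the local geometry of each member is determined by a binary octic, and that the root types of the octic give a classification. Cl\'ery and Ferapontov \cite{CF} identified the generic member with the hyperelliptic divisor of genus three. For first-order Lagrangians $\int f(\nabla u)\,dx$, the generic integrable density is a Picard modular form \cite{FO,CFOZ}.

The variational counterpart of the Hessian equations is the class of second-order Lagrangians
\[
\int f(\Hess u)\,dx ,
\]
whose Euler--Lagrange equations have order four. Ferapontov, Pavlov and Xue \cite{FPX} related the case of two variables to the WDVV equations. In three variables they found examples and observed that $f$ transforms like a Siegel modular form of weight $-1$. They also classified the densities $f(u_{12},u_{13},u_{23})$ \cite{FPX,XFP}. The general problem in three variables is recorded as unfinished in \cite{XFP}.

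This article solves that problem when the symbol is irreducible, which is assumed throughout. The plan is Smith's, with ternary quartics in place of binary octics. The generic answer is not a modular form but the normal function of an algebraic cycle. The sections and their main theorems, stated informally, are as follows.

Section~\ref{background} defines equivalence and integrability. Sections~\ref{kernel} and~\ref{twoint} turn integrability into a linear condition on the derivative of the symbol $Q$. In three variables they solve this condition by means of an explicit cubic covariant $J(Q)$.

Section~\ref{master} constructs the generic solution.
\begin{thmCer}
Let $C$ be the curve of genus three with period matrix $\tau$, and let $\Sigma$ be a chain in its Jacobian bounding the Ceresa cycle $C-C^-$. Then
\[
\ff(\tau)=\int_\Sigma dz_1\wedge dz_2\wedge dz_3
\]
is an integrable density, and its characteristic curve is $C$.
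\end{thmCer}

Section~\ref{streq} describes all solutions locally.
\begin{thmStr}
A density in three variables is integrable if and only if
\[
dQ=c\,J(Q)+\gamma*Q,\qquad d\gamma=c^2\,\mathcal P(Q)-\gamma\,dU\,\gamma
\]
for a constant $c$ and a symmetric matrix $\gamma(U)$, where $U=\Hess u$. This polynomial system is completely integrable.
\end{thmStr}

Section~\ref{moduli} gives the classification. A density is called flat if it is locally equivalent to a quadratic one, whose equation is linear.
\begin{thmCla}
Germs of non-flat integrable densities in three variables, up to equivalence, correspond bijectively to irreducible plane quartics, up to projective equivalence. Under analytic continuation they form 21 classes, one for each singularity type. The class of smooth quartics is that of $\ff$.
\end{thmCla}
The generic Hessian equation of \cite{FHK,Smith,CF} is recovered there as the branch locus of $\ff$.

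Section~\ref{more} treats the analogue for Lagrangians of Smith's question about more independent variables. For Hessian equations, see \cite{FKN}.
\begin{thmHig}
In four or more variables, an integrable density whose symbol is not a cone is flat.
\end{thmHig}

Several ingredients are due to others. The description of reductions by a kernel on a curve follows \cite{GT,OS,KK}, and the Lax pair in Section~\ref{master} is of Krichever's Whitham type \cite{Kr}. Covariant bidifferentials on plane curves go back to Klein \cite{Klein}. Collino and Pirola \cite{CP} proved that the infinitesimal invariant of the Ceresa cycle in genus three is the equation of the curve, and Hain \cite{Hain} identified it with a Teichm\"uller modular form. Our formula for the symbol of $\ff$ is a version of their results with an explicit constant, and its proof uses the adjoint forms of \cite{CP}. No computer algebra is needed.

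\section{Background}\label{background}

All objects are holomorphic; real-analytic densities are included by complexification. Let $E=\C^n$ with $n\ge3$, and let $\Sy$ be the space of symmetric $n\times n$ matrices. For $p,q\in E$ write $pq=\frac12(pq^t+qp^t)\in\Sy$ and $p^2=pp^t$.

A \textbf{density} is a function $f$ on a connected open set $\mathcal U\subset\Sy$. Its derivative in the direction $X\in\Sy$ is $D_Xf=\sum f^{ab}X_{ab}$, with $f^{ab}=f^{ba}$. The Euler--Lagrange equation and its \textbf{symbol} are
\begin{equation}\label{EL}
\sum_{a,b}\frac{\partial^2}{\partial x^a\partial x^b}f^{ab}(\Hess u)=0,
\qquad Q_U(p)=d^2f_U(p^2,p^2).
\end{equation}
We write $Q(p,q,r,s)$ for the polarization of $Q$, so that
\[
dQ_p(q)=4Q(p,p,p,q)=4\,d^2f(p^2,pq).
\]
Let $C=C_U\subset\mathbb P(E)$ be the hypersurface $Q=0$, and let $\hat C\subset E\setminus0$ be its cone. \emph{We assume that $Q_U$ is an irreducible polynomial for every $U\in\mathcal U$.} Some such condition is needed for a finite classification: integrable densities in two variables, whose symbols split into linear factors, depend on arbitrary functions \cite{FPX}.

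A \textbf{null Lagrangian} is a linear combination of $1$ and the minors of $U$. The following fact is well known.

\begin{lemma}\label{null}
A function on $\mathcal U$ has zero symbol if and only if it is a null Lagrangian.
\end{lemma}
\begin{proof}
Minors are affine along rank-one lines, so they have zero symbol. For the converse it suffices to treat polynomials, by Taylor expansion. Those with zero symbol form a $GL(n)$-submodule of $\C[\Sy]$. The highest weight vectors of $\C[\Sy]$ are the products of leading principal minors. Such a product is affine in $U_{11}$ only if it has at most one factor.
\end{proof}

\textbf{Equivalence} of densities is generated by adding null Lagrangians, multiplying by nonzero constants, translating $U$, and the transformations
\begin{equation}\label{equiv}
\tilde f(U)=\frac{f(AUA^t)}{\det A},\qquad
\tilde f(U)=\frac{f(MU)}{\det M},\quad M=(I+U\Gamma)^{-1},
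\end{equation}
with $A\in GL(n)$ and $\Gamma\in\Sy$. The translations and (\ref{equiv}) generate the action of $Sp(2n)$ in weight $-1$ used in \cite{FPX}. The symbols transform by
\begin{equation}\label{symtr}
\tilde Q_U(p)=\frac{Q_{AUA^t}(Ap)}{\det A},\qquad
\tilde Q_U(p)=\frac{Q_{MU}(Mp)}{\det M}.
\end{equation}
For the second formula, replace $U$ by $U+tp^2$ and put $\kappa=p^t\Gamma Mp$. Then $MU$ increases by $t(1+\kappa t)^{-1}(Mp)^2$, and $1/\det M$ is multiplied by $1+\kappa t$. Now differentiate twice at $t=0$.

A density is \textbf{flat} if it is locally equivalent to a quadratic form in $U$.

\subsection{Hydrodynamic Reductions}
One looks for solutions with $\Hess u=U(R^1,\dots,R^k)$, where the phases $R^i(x)$ satisfy
\begin{equation}\label{hydro}
dR^i=\varphi_i\;p_i(R)\cdot dx
\end{equation}
with unspecified factors $\varphi_i(x)$. The vectors $p_i(R)\in E$ are pairwise independent. For $U(R(x))$ to be a Hessian, $\partial_iU=\partial U/\partial R^i$ must be a multiple of $p_i^2$, and we absorb the multiple into $p_i$. Cross-differentiation then gives
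\begin{equation}\label{darboux}
\partial_iU=p_i^2,\qquad \partial_jp_i=\beta_{ij}\,p_j,\qquad \beta_{ij}=\beta_{ji}\qquad(i\ne j).
\end{equation}
These relations imply Tsarev's commutativity conditions for (\ref{hydro}), so $R$ can be prescribed arbitrarily along a generic line \cite{Ts}.

\begin{defn}[Integrability]
A solution of (\ref{darboux}) is a \textbf{$k$-component reduction} if $U(R(x))$ satisfies (\ref{EL}) for every solution $R(x)$ of (\ref{hydro}). A density is \textbf{$k$-integrable} if, for every $U$ and generic $p_1,\dots,p_k\in\hat C_U$, some $k$-component reduction takes these values at $R=0$. It is \textbf{integrable} if it is $k$-integrable for all $k$.
\end{defn}

In \cite{FPX,XFP}, Equation~(\ref{EL}) is first rewritten as a first-order system with an auxiliary field. Forgetting that field turns a reduction of the system into a reduction in the present sense.

\begin{lemma}\label{red}
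A solution of (\ref{darboux}) is a reduction if and only if, for all $i\neq j$,
\begin{equation}\label{redeq}
Q(p_i)=0,\qquad d^3f(p_i^2,\,p_ip_j,\,p_j^2)+3\beta_{ij}\,Q(p_i,p_i,p_j,p_j)=0 .
\end{equation}
\end{lemma}
\begin{proof}
Define $W_i(R)$ by $W_i\cdot q=Q(p_i,p_i,p_i,q)$. Then $\sum_b\partial f^{ab}/\partial x^b=\sum_i\varphi_iW_i^a$. Differentiating (\ref{hydro}) and using (\ref{darboux}) gives
\[
\nabla\varphi_i=\varphi_i^2\,\partial_ip_i+\psi_i\,p_i ,
\]
where the values of $\varphi_i$ and $\psi_i$ at a point are arbitrary. So the left side of (\ref{EL}) is
\[
\sum_i\big(\psi_i\,Q(p_i)+\varphi_i^2\,\partial_i(Q(p_i))\big)+\sum_{i\ne j}\varphi_i\varphi_j\;p_j\cdot\partial_jW_i .
\]
The coefficient $p_j\cdot\partial_jW_i$ is the second expression in (\ref{redeq}), which is symmetric in $i$ and $j$.
\end{proof}

\section{A Preferred Kernel}\label{kernel}

Fix an irreducible quartic $Q$ on $E$.

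\begin{defn}
A \textbf{variation} is a linear map $L$ from $\Sy$ to quartics of the form $L(X)(p)=K(X,p^2,p^2)$, where $K$ is a symmetric trilinear form on $\Sy$. It is \textbf{admissible}, with \textbf{kernel} $\beta$, if $\beta$ is a symmetric rational function on $\hat C\times\hat C$ and
\begin{equation}\label{adm}
K(p^2,p^2,q^2)=-\beta(p,q)\,dQ_p(q),\qquad
K(p^2,pq,q^2)=-3\beta(p,q)\,Q(p,p,q,q).
\end{equation}
\end{defn}

The left sides of (\ref{adm}) are $L(q^2)(p)$ and $\frac14\,d(L(q^2))_p(q)$, so they depend only on $L$. If the line through $p$ and $q$ is not contained in $C$, then one of $dQ_p(q)$, $dQ_q(p)$, $Q(p,p,q,q)$ is nonzero. Hence $\beta$ is regular at such pairs, even at singular points of $C$. It is homogeneous of degree one in each argument.

The basic example of a variation is $DQ:X\mapsto D_XQ_U$, for which $K=d^3f$.

\begin{lemma}\label{zero}
If a variation satisfies $L(q^2)(p)=0$ for all $p,q\in\hat C$, then $L=0$.
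\end{lemma}
\begin{proof}
The matrices $q^2$ with $q\in\hat C$ span $\Sy$, because $C$ lies in no quadric. So $L(X)=\lambda(X)Q$ for a linear form $\lambda$. The symmetry of $K$ gives $d(L(p^2))_p(q)=4L(pq)(p)$, that is, $\lambda(p^2)\,dQ_p(q)=4\lambda(pq)\,Q(p)$. Hence $\lambda(p^2)=0$ on $\hat C$, and $\lambda=0$.
\end{proof}

For a matrix $A$ and a symmetric matrix $\gamma$, put $\gamma(p,q)=p^t\gamma q$ and
\[
(A\cdot Q)(p)=\tr(A)\,Q(p)-dQ_p(Ap),\qquad (\gamma*Q)(X)=(X\gamma)\cdot Q .
\]
The map $U\mapsto MU$ has differential $X\mapsto MXM^t$, and $\Gamma M$ is symmetric. Differentiating the second formula in (\ref{symtr}) therefore gives
\begin{equation}\label{dtr}
D_X\tilde Q(p)=\frac{(D_{MXM^t}Q)(Mp)}{\det M}+\big((\Gamma M)*\tilde Q\big)(X)(p).
\end{equation}
Taking $f$ quadratic and $U=0$ shows that $\gamma*Q$ is a variation. Since
\[
(\gamma*Q)(q^2)(p)=\gamma(q,q)\,Q(p)-\gamma(p,q)\,dQ_p(q),
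\]
it is admissible with kernel $\gamma(p,q)$.

For the rest of this section $n=3$. Write $Q=\sum Q_{abcd}\,p_ap_bp_cp_d$ with symmetric coefficients, and let $Q_X$ be the matrix with entries $\sum_{c,d}Q_{abcd}X_{cd}$. Let $H(p)=\det Q_{p^2}=\sum H_{abcdef}\,p_a\cdots p_f$ be the Hessian, again with symmetric coefficients. Define $J(Q)$ to be the variation whose trilinear form $K_Q$ satisfies
\begin{equation}\label{J}
K_Q(X,X,X)=-9\det Q_X-15\sum H_{abcdef}X_{ab}X_{cd}X_{ef}.
\end{equation}
It is cubic in $Q$, and $K_{Q\circ A}(X,X,X)=(\det A)^2K_Q(Y,Y,Y)$ with $Y=AXA^t$.

\begin{lemma}\label{betaQ}
The variation $J(Q)$ is admissible; call its kernel $\beta_Q$. Near a smooth point of $C$ that is not a flex, let $p(z)\in\hat C$ be a parametrization with $\det(p,p',\cdot)=dQ_p$. Then
\[
\beta_Q(p(z),p(w))=\frac1{4(z-w)^2}+\text{holomorphic}.
\]
\end{lemma}
\begin{proof}
Admissibility is verified in Appendix~\ref{appx}. The Gram determinant of $Q_{p^2}$ in a basis $p,p',e$ gives $Q(p,p,p',p')=-16H(p)$. Differentiating $dQ_p(p')=0$ then gives $dQ_p(p'')=192H(p)$, so
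\[
dQ_{p(z)}(p(w))=96H(p)(w-z)^2+\cdots .
\]
Since $K_Q(p^2,p^2,p^2)=-24H(p)$, Equation~(\ref{adm}) shows that $(z-w)^2\beta_Q$ is holomorphic and equals $\frac14$ on the diagonal. It is symmetric, so it has no term linear in $z-w$.
\end{proof}

\begin{lemma}\label{seven}
Every admissible variation is $L=cJ(Q)+\gamma*Q$ for a unique $c\in\C$ and a unique symmetric $\gamma$. Its kernel is $c\beta_Q+\gamma$, and for all $p\in E$,
\begin{equation}\label{sextic}
L(p^2)(p)=-24\,cH(p)-3\gamma(p,p)\,Q(p).
\end{equation}
\end{lemma}
\begin{proof}
Let $q$ be a smooth point that is not a flex. Then $\beta(\cdot,q)$ is a section of $\cO_C(1)$ that is regular away from $q$. By (\ref{adm}) it has at most a double pole at $q$. The sheaf $\cO_C(1)$ is the dualizing sheaf of an integral curve of arithmetic genus three, so such sections form a space of dimension four by Riemann--Roch. It is spanned by the linear forms and $\beta_Q(\cdot,q)$. Thus
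\[
\beta(p,q)=c(q)\,\beta_Q(p,q)+\ell_q(p),
\]
where $c(q)$ and the linear form $\ell_q$ depend holomorphically on $q$.

By symmetry, $(c(q)-c(p))\beta_Q(p,q)=\ell_p(q)-\ell_q(p)$. The right side has no pole on the diagonal, so $dc=0$ and $c$ is constant. Then $\ell_q(p)=\ell_p(q)$ is a symmetric bilinear form $\gamma$. Lemma~\ref{zero} applies to $L-cJ(Q)-\gamma*Q$. Uniqueness holds because $\beta_Q$ has a pole, and (\ref{sextic}) follows by evaluation.
\end{proof}

\section{2-Integrability}\label{twoint}

Let $n\ge3$ again. For Hessian equations, two-component reductions always exist and three components are decisive \cite{FHK}. Here two components are decisive.

\begin{thm}\label{criterion}
The following are equivalent:
\begin{enumerate}
\item $f$ is 2-integrable;
\item the variation $DQ$ is admissible at every $U$;
\item $f$ is integrable, and its $k$-component reductions depend on $(n-1)k$ functions of one variable.
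\end{enumerate}
In this case put $\beta_{ij}=\beta(U;p_i,p_j)$, and let $\delta_l$ be the derivation with $\delta_lU=p_l^2$ and $\delta_lp_i=\beta_{il}p_l$ for $i\neq l$. Then for distinct $i,j,l$,
\begin{equation}\label{GTid}
\delta_l\beta_{ij}=\beta_{il}\beta_{jl}.
\end{equation}
\end{thm}

\begin{proof}
Clearly (3) implies (1). Assume (1). Applying $\partial_j$ to $Q(p_i)=0$ gives the first equation in (\ref{adm}) for both orders of $p_1,p_2$, with $\beta=\beta_{12}$. Lemma~\ref{red} gives the second. This proves (2).

Assume (2). Write $D_j=D_{p_j^2}$ and $T_{ij}=dQ_{p_i}(p_j)$. The first equation in (\ref{adm}) reads
\[
D_jQ(p_i)+\beta_{ij}T_{ij}=0 .
\]
It says that the derivations $\delta_l$ preserve the constraints $Q_U(p_i)=0$. Applying $\delta_l$ to it gives
\begin{align*}
0={}&D_lD_jQ(p_i)+2\beta_{jl}D_{p_jp_l}Q(p_i)+12\beta_{ij}\beta_{il}\,Q(p_i,p_i,p_j,p_l)\\
&+\beta_{il}\,d(D_jQ)_{p_i}(p_l)+\beta_{ij}\,d(D_lQ)_{p_i}(p_j)\\
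&+\beta_{ij}\beta_{jl}T_{il}+(\delta_l\beta_{ij})T_{ij}.
\end{align*}
The first two lines are symmetric in $j$ and $l$. So the quantities $\Delta_{ij}=\Delta_{ji}=\delta_l\beta_{ij}-\beta_{il}\beta_{jl}$ satisfy $\Delta_{ij}T_{ij}=\Delta_{il}T_{il}$.

Suppose that $\Delta_{12}$ is not identically zero on $\hat C_U^3$. Multiplying three of these relations gives
\[
T_{12}T_{23}T_{31}=T_{13}T_{21}T_{32}
\]
identically. Take $p_1$ general on a general plane section of $C$, which is an irreducible quartic curve. Its tangent line meets the curve transversally at another point $p_2$. Then $T_{12}=0$ and $T_{21}\ne0$, while $T_{13}T_{32}\neq0$ for general $p_3$. This is a contradiction, and (\ref{GTid}) follows.

Now consider (\ref{darboux}) with $\beta_{ij}=\beta(U;p_i,p_j)$, for unknowns $U$ and $p_i\in\hat C_U$ near generic values. The system prescribes every derivative of $U$, and every derivative of $p_i$ except $\partial_ip_i$. It is compatible, because
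\[
\partial_l\partial_jU=2\beta_{jl}\,p_jp_l,\qquad
\partial_l\partial_jp_i=\beta_{jl}(\beta_{il}p_j+\beta_{ij}p_l)
\]
are symmetric in $j,l$. By Darboux's theorem \cite[Livre III, Ch.~I]{Da}, it has a unique solution once $U(0)$ is given and each $p_i$ is given along the $R^i$-axis, in local coordinates on the cone. These solutions are reductions, by (\ref{adm}) and Lemma~\ref{red}.
\end{proof}

By (\ref{symtr}) and (\ref{dtr}), equivalences preserve admissibility, and hence integrability. For $n=3$, Lemma~\ref{seven} shows that $f$ is integrable if and only if
\begin{equation}\label{first}
DQ=cJ(Q)+\gamma*Q
\end{equation}
for some functions $c(U)$ and $\gamma(U)$. These are unique, and therefore holomorphic. Replacing $f$ by $\lambda f$ replaces $c$ by $\lambda^{-2}c$ and leaves $\gamma$ unchanged. The two transformations (\ref{equiv}) preserve $c$ and give, respectively,
\begin{equation}\label{gtr}
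\tilde\gamma(U)=A^t\gamma(AUA^t)A,\qquad
\tilde\gamma(U)=M^t\gamma(MU)M+\Gamma M .
\end{equation}

\begin{cor}\label{flat}
An integrable density is flat if and only if its kernel is bilinear at every $U$.
\end{cor}
\begin{proof}
Quadratic densities have kernel zero, and bilinearity is preserved by equivalences. Conversely, let $\beta=\gamma$ be bilinear. Equation~(\ref{GTid}) becomes $(D_{r^2}\gamma)(p,q)=-\gamma(p,r)\gamma(r,q)$, so $D_X\gamma=-\gamma X\gamma$. By (\ref{dtr}), an equivalence makes $\gamma$ vanish at one point, and then it vanishes nearby. So $Q$ is constant by Lemma~\ref{zero}, and $f$ is quadratic modulo null Lagrangians by Lemma~\ref{null}.
\end{proof}

\section{The Ceresa Lagrangian}\label{master}

Let $n=3$. Let $C$ be a non-hyperelliptic curve of genus three, with canonical cycles $A_a,B_a$, normalized differentials $\omega=(\omega_1,\omega_2,\omega_3)$ and period matrix $\tau$. By the local Torelli theorem, $\tau$ is a local coordinate on the space of such marked curves, and it ranges over an open subset of $\Sy$. The canonical model of $C$ has a unique equation $Q_\tau$ for which
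\begin{equation}\label{residue}
\omega=p\,\frac{\det(p,dp,e)}{d(Q_\tau)_p(e)},
\end{equation}
where $e\in E$ is arbitrary.

Let $z=\int\omega$ be an Abel map to $\C^3/(\mathbb Z^3+\tau\mathbb Z^3)$, with any additive constant. The Ceresa cycle $z(C)-(-z)(C)$ \cite{Ce} bounds a 3-chain $\Sigma$, which we choose continuously in $\tau$. Define
\[
\ff(\tau)=\int_\Sigma dz_1\wedge dz_2\wedge dz_3 .
\]
Adding a cycle to $\Sigma$ adds a combination of minors of $\tau$. The additive constant plays no role, since a $(3,0)$-form vanishes on a chain swept out by complex curves. Thus $\ff$ is well defined modulo null Lagrangians.

Let $B$ be the symmetric bidifferential on $C$ with zero $A$-periods whose only singularity is $dy\,dy'/(y-y')^2$ on the diagonal. We use the classical Schiffer--Rauch formulas \cite{Fay}. If $y$ is a coordinate at $P\in C$ and $q=(\omega/dy)(P)$, there is a first-order deformation of $C$, trivial away from $P$, with
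\begin{equation}\label{rauch}
\dot\tau=q^2,\qquad \dot\omega=\frac{q}{2\pi i}\,B(P,\cdot).
\end{equation}
Here $B$ is evaluated at $P$ in the coordinate $y$.

\begin{thm}\label{ceresa}
The function $\ff$ is holomorphic and has symbol $\frac{i}{\pi}Q_\tau$. It is an integrable density, with $c=2\pi i$.
\end{thm}

\begin{proof}
\emph{The first derivative.} Identify the Jacobians with a fixed real torus by $z=\alpha+\tau\rho$, where $\alpha,\rho\in\mathbb R^3/\mathbb Z^3$. Then $dz$ becomes $\theta=d\alpha+\tau\,d\rho$. Put $\Omega_1=\theta_2\wedge\theta_3$, and define $\Omega_2,\Omega_3$ cyclically.

Let $\tau$ depend on a real parameter, and let $v$ be the velocity field of the embedding of $C$ in the torus. Let $\Psi$ be a 3-form with constant coefficients, which may depend on the parameter. The map $-1$ changes the sign of $\Psi$, so Stokes' theorem gives
\begin{equation}\label{stokes}
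\frac{d}{dt}\int_\Sigma\Psi=\int_\Sigma\dot\Psi+2\int_C\iota_v\Psi .
\end{equation}
For $\Psi=\theta_1\wedge\theta_2\wedge\theta_3$ the last term vanishes, since $\theta_a\wedge\theta_b=0$ on $C$. Hence $\ff$ is holomorphic and
\begin{equation}\label{df}
D_X\ff=\sum_{a,b}X_{ab}\int_\Sigma d\rho_a\wedge\Omega_b .
\end{equation}
We also note that, by Riemann's bilinear relation, every holomorphic differential $\eta$ satisfies
\begin{equation}\label{riemann}
\int_C\eta\wedge d\rho_a=\oint_{A_a}\eta .
\end{equation}

\emph{The second derivative.} Fix $p\in E$ with $Q_\tau(p)\ne0$, and move along $\tau+tp^2$. Choose unimodular linear coordinates $(x_1,x_2,x_3)$ on $E$ in which $p=(1,0,0)$ and the line $x_3=0$ is transverse to $C$. In this step, components of $z$, $\theta$ and $\omega$ refer to these coordinates.

We have $D_{p^2}\ff=\int_\Sigma(p\cdot d\rho)\wedge\theta_2\wedge\theta_3$, and the integrand is independent of $t$. By (\ref{stokes}),
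\[
D_{p^2}^2\ff=2\int_C\eta\wedge(p\cdot d\rho),\qquad \eta=\dot z_2\,\omega_3-\dot z_3\,\omega_2 .
\]
The form $\eta$ is single-valued, because the periods of $z_2$ and $z_3$ are constant. It is unchanged when a tangent field is added to $v$, so it may be computed with local holomorphic parametrizations. Hence it is holomorphic. By (\ref{riemann}), $D_{p^2}^2\ff$ is twice the coefficient of $\omega_1$ in $\eta$.

Let $g(\xi)=Q_\tau(\xi,1,0)$. It has leading coefficient $Q_\tau(p)$ and simple roots $\xi_1,\dots,\xi_4$. At the point $P_j=(\xi_j:1:0)$ use the coordinate $y=x_3/x_2$. By (\ref{residue}),
\[
q_j=(\omega/dy)(P_j)=(\xi_j,1,0)/g'(\xi_j).
\]
The sum $\sum_j\xi_j^m/g'(\xi_j)$ is zero for $m\le2$ and equals $1/Q_\tau(p)$ for $m=3$. Therefore
\[
p^2=Q_\tau(p)\sum_j\xi_j\,g'(\xi_j)\,q_j^2 .
\]
By (\ref{rauch}), away from the points $P_j$ we have
\[
\dot\omega_3=0,\qquad \dot\omega_2=\frac{Q_\tau(p)}{2\pi i}\sum_j\xi_j\,B(P_j,\cdot).
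\]
So $\dot z_3$ is constant, and $\dot z_2$ is a meromorphic function with the same principal parts as $-\frac{Q_\tau(p)}{2\pi i}\,x_1/x_3$. Hence $\eta\equiv-\frac{Q_\tau(p)}{2\pi i}\,\omega_1$ modulo $\omega_2,\omega_3$. This gives $D_{p^2}^2\ff=\frac i\pi Q_\tau(p)$.

\emph{Integrability.} Use (\ref{residue}) to regard $B$ as a function on $\hat C\times\hat C$ of degree one in each argument. By Lemma~\ref{betaQ}, $B-4\beta_{Q_\tau}$ is holomorphic outside finitely many points of $C\times C$, and hence everywhere. So it is a symmetric bilinear form, say $2\pi i\gamma$.

Differentiate the identity $Q_\tau(\omega)=0$ along the deformation (\ref{rauch}). For $p,q\in\hat C$ this gives
\[
D_{q^2}Q_\tau(p)=-\frac{B(p,q)}{2\pi i}\,d(Q_\tau)_p(q).
\]
Now $DQ_\tau$ is a variation, since $Q_\tau$ is a constant multiple of a symbol. Lemma~\ref{zero} shows that $DQ_\tau=\frac2{\pi i}J(Q_\tau)+\gamma*Q_\tau$. Multiplying by $i/\pi$ gives (\ref{first}) with $c=2\pi i$.
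\end{proof}

The same formulas provide a dispersionless Lax pair.

\begin{cor}
Let $\Hess u$ take values in the domain of $\ff$. Then $u$ solves the Euler--Lagrange equation of $\ff$ if and only if, locally, the additive constants in the Abel maps $z(x,\cdot)$ can be chosen so that
\[
\kappa:=\sum\varepsilon^{bcd}\,\frac{\partial z_c}{\partial x^b}\,\omega_d=0 .
\]
This is the compatibility condition of the system $\partial S/\partial x^a=z_a(x,P)$, with $P\in C$ as parameter.
\end{cor}
\begin{proof}
The symmetry of $u_{bce}$ gives $\sum_b\partial\Omega_b/\partial x^b=0$. It also shows that $\kappa$ is a single-valued holomorphic differential, equal to $\sum\varepsilon^{bcd}\theta_c(v_b)\,\omega_d$, where $v_b$ is the velocity in the direction $x^b$. Write $\kappa=\sum\kappa^a\omega_a$. By (\ref{stokes}) and (\ref{riemann}),
\[
\sum_b\frac{\partial}{\partial x^b}\int_\Sigma d\rho_a\wedge\Omega_b=2\kappa^a .
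\]
By (\ref{df}), the Euler--Lagrange equation says that the vector $(\kappa^a)$ has zero divergence. Adding a function of $x$ to $z$ adds its curl to this vector.
\end{proof}

\section{The Structure Equations}\label{streq}

\begin{thm}\label{structure}
Let $n=3$. There is a polynomial map $\mathcal P$, homogeneous of degree four, from quartics to linear maps $\Sy\to\Sy$, with the following properties.
\begin{enumerate}
\item A density is integrable if and only if there are a constant $c$ and a function $\gamma(U)$ with
\begin{equation}\label{system}
\begin{split}
D_XQ&=c\,J(Q)(X)+(\gamma*Q)(X),\\
D_X\gamma&=c^2\,\mathcal P(Q)(X)-\gamma X\gamma .
\end{split}
\end{equation}
It is flat if and only if $c=0$.
\item The system (\ref{system}) is completely integrable. Any values of $c$, $Q$ and $\gamma$ at a point, with $Q$ irreducible, are attained by a germ of an integrable density. This germ is unique modulo null Lagrangians.
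\end{enumerate}
\end{thm}

\begin{proof}
The idea is to obtain the closure of the system from $\ff$ and to extend it to singular quartics by continuity.

\emph{Step 1: models.} Let $Q_0$ be smooth and $\gamma_0$ arbitrary. Some density equivalent to $\ff$ has $c=1$ and $(Q,\gamma)=(Q_0,\gamma_0)$ at $U=0$. Indeed, rescale $\ff$ so that $c=1$, and translate a period matrix of the curve $Q_0=0$ to the origin. The first transformation in (\ref{equiv}) then achieves $Q=Q_0$; note that $A=\lambda I$ multiplies $Q$ by $\lambda$. The second achieves $\gamma=\gamma_0$.

\emph{Step 2: the map $\mathcal P$.} Cross-differentiating (\ref{first}) with $c=1$ gives a linear equation for $\Pi(X)=D_X\gamma$:
\begin{equation}\label{lin}
\big(Y\Pi(X)-X\Pi(Y)\big)\cdot Q=\Theta(Q,\gamma)(X,Y),
\end{equation}
where $\Theta$ is a polynomial.

Suppose that $C$ is smooth or has a single node. Then its projective automorphism group is finite. Since also $I\cdot Q=-Q$, the map $A\mapsto A\cdot Q$ is injective. So a solution of the homogeneous equation satisfies $Y\Pi(X)=X\Pi(Y)$. This gives $\Pi(X)=X\Pi(I)$ and $[X,Y]\,\Pi(I)=0$, whence $\Pi=0$. Thus the left side of (\ref{lin}) is injective on an open set of quartics whose complement has codimension two.

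By Step~1, Equation~(\ref{lin}) is solvable for smooth $Q$. By continuity it is solvable on this whole open set. Its unique solution $G(Q,\gamma)$ is regular there, and therefore extends to a polynomial. Put $\mathcal P(Q)=G(Q,0)$. Differentiating (\ref{gtr}) at $U=0$ for the models shows that $G(Q,\Gamma)(X)=\mathcal P(Q)(X)-\Gamma X\Gamma$ and that $\mathcal P(\lambda Q)=\lambda^4\mathcal P(Q)$. So all constant multiples of the models satisfy (\ref{system}).

\emph{Step 3: existence.} The Frobenius conditions for (\ref{system}) are polynomial in $(c,Q,\gamma)$. They hold whenever $c\ne0$ and $Q$ is smooth, because a solution passes through each such point. So they hold identically.

Let $Q(U)$ be the solution with given values at $U=0$. Its Taylor term of degree $m$ depends polynomially on these values. For generic values it is the symbol of a homogeneous polynomial of degree $m+2$. This is a linear condition, so it holds for all values. Hence $Q(U)$ is the symbol of a formal power series $f$.

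By Lemma~\ref{null}, the symbol map is injective on homogeneous polynomials of degree four. So the fourth derivatives of $f$ are fixed linear combinations of the second derivatives of $Q$, and $f$ converges. It is integrable by (\ref{first}).

\emph{Step 4: necessity.} Let $f$ be any integrable density, with functions $c$ and $\gamma$ as in (\ref{first}). Fix $U_0$. Let $f_0$ be the density from Step~3 that has the same values of $c$, $Q$, $\gamma$ at $U_0$, and denote its matrix function by $\gamma^0$. Both kernels satisfy (\ref{GTid}). At $U_0$ the two identities differ only in the terms that contain derivatives of $c$ and $\gamma$. Subtracting them gives
\[
(D_{r^2}c)\,\beta_Q(p,q)+\big(D_{r^2}\gamma-D_{r^2}\gamma^0\big)(p,q)=0\qquad(p,q,r\in\hat C).
\]
Since $\beta_Q$ has a pole and the $r^2$ span $\Sy$, we get $dc=0$ and $d\gamma=d\gamma^0$ at $U_0$. So $f$ satisfies (\ref{system}).

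Uniqueness now follows from the Frobenius theorem and Lemma~\ref{null}. The criterion for flatness is Corollary~\ref{flat}.
\end{proof}

\section{The Classification}\label{moduli}

Let $n=3$. For an irreducible quartic $Q$, let $\mathcal I_Q\subset\cO_{\mathbb P^2}$ be the ideal sheaf generated by $Q$ and its first derivatives. We use the following classical facts \cite{BG,Na,GLS}. An irreducible quartic has only simple singularities, and its set of singularities is one of the following 21 \textbf{types}:
\[
\begin{array}{c|l}
\text{geometric genus}&\text{singularities}\\\hline
3&\text{none}\\
2&A_1,\ A_2\\
1&2A_1,\ A_1{+}A_2,\ 2A_2,\ A_3,\ A_4\\
0&3A_1,\ 2A_1{+}A_2,\ A_1{+}2A_2,\ 3A_2,\ A_1{+}A_3,\ A_2{+}A_3,\\
&A_1{+}A_4,\ A_2{+}A_4,\ A_5,\ A_6,\ D_4,\ D_5,\ E_6
\end{array}
\]
The irreducible quartics of each type form a nonempty connected submanifold, or \textbf{stratum}, of the space of quartics. Its tangent space at $Q$ is $H^0(\mathcal I_Q(4))$, and its codimension is the total Milnor number $\mu$.

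\begin{lemma}\label{range}
For irreducible $Q$, the linear map
\[
\mathcal J(Q):\Sy\oplus\mathfrak{gl}(3)\to\{\text{quartics}\},\qquad (X,A)\mapsto J(Q)(X)+A\cdot Q,
\]
has image $H^0(\mathcal I_Q(4))$. The determinant of this $15\times15$ matrix is a nonzero constant multiple of the discriminant of $Q$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the image and $\mathcal T$ the kernel of $dQ:T_{\mathbb P^2}|_C\to\cO_C(4)$. Then $H^0(\mathcal N)=H^0(\mathcal I_Q(4))/\C Q$. Since $H^1(T_{\mathbb P^2}(-4))=0$, every section of $T_{\mathbb P^2}|_C$ comes from $\mathfrak{gl}(3)$. So the kernel of the connecting map $H^0(\mathcal N)\to H^1(\mathcal T)$ consists of the classes of the quartics $A\cdot Q$. These quartics include $Q$ itself.

Let $r\in\hat C$ be a smooth point that is not a flex. By (\ref{adm}), the restriction of $J(Q)(r^2)$ to $C$ is $dQ(v_r)$, where $v_r(p)=-\beta_Q(p,r)\,r$. This is a section of $T_{\mathbb P^2}|_C$ that is regular away from $r$. Hence $J(Q)(r^2)\in H^0(\mathcal I_Q(4))$, and the image of $\mathcal J(Q)$ lies in that space.

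If $r=p(0)$, then $r\equiv-z\,p'(z)+O(z^2)$ modulo $p(z)$. By Lemma~\ref{betaQ}, $v_r$ has a simple pole at $r$, with polar part tangent to $C$. The image of $J(Q)(r^2)$ in $H^1(\mathcal T)$ is, up to sign, the class of this polar part. Such classes span $H^1(\mathcal T)$, because $H^1(\mathcal T(r_1+\dots+r_m))=0$ for large $m$. This proves the first statement.

It follows that $\det\mathcal J(Q)$ is nonzero at smooth quartics and vanishes at nodal ones. Its degree is $6\cdot3+9=27$, which is the degree of the irreducible discriminant.
\end{proof}

This is the counterpart of the coincidence that drives Smith's classification, where a $9\times9$ determinant is the discriminant of a binary octic. A determinantal formula of this shape for the discriminant of a quartic is classical \cite[Ch.~13]{GKZ}.

The next definition, adapted from \cite{Smith}, combines equivalence with analytic continuation.

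\begin{defn}[Leaf-equivalence]
Two integrable densities are \textbf{leaf-equivalent} if they are the ends of a finite chain of integrable densities in which any two neighbours have equivalent germs at some points.
\end{defn}

\begin{thm}\label{classification}
Consider non-flat integrable densities in three variables.
\begin{enumerate}
\item Two germs are equivalent if and only if their curves $C$ are projectively equivalent. Every irreducible plane quartic occurs.
\item The type of $C_U$ does not depend on $U$, and two densities are leaf-equivalent if and only if they have the same type. So there are exactly 21 classes.
\item A density has smooth symbol if and only if it is locally equivalent to $\ff$.
\item The elements of $\mathfrak{sp}(6)$ that preserve $f$ modulo null Lagrangians form a Lie algebra of dimension $\mu$.
\end{enumerate}
\end{thm}

\begin{proof}
Any germ can be moved to $U=0$ and normalized so that $c=1$ and $\gamma(0)=0$. By Theorem~\ref{structure} it is then determined by $Q_0$, which is an arbitrary irreducible quartic. The first transformation in (\ref{equiv}) preserves this normalization. It carries $Q_0$ to any equation of any projectively equivalent curve. Conversely, equivalences act projectively on $C$ by (\ref{symtr}). This proves (1), and (3) follows from Theorem~\ref{ceresa}.

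Let $c=1$. By Lemma~\ref{range}, the columns of $\mathcal J$ are vector fields tangent to every stratum. Along a path in $\mathcal U$, the symbol evolves by a time-dependent combination of these fields. So it stays in one stratum, and the type is an invariant of leaf-equivalence.

The same lemma shows that $(U,A)\mapsto(\det A)^{-1}\,Q_U\circ A$ is a submersion into this stratum. By (1), the leaf-equivalence classes therefore divide each stratum into disjoint open sets. The strata are connected, which proves (2).

Finally, germs at $0$ with $c=1$ are parametrized by $(Q,\gamma)$, and $\mathfrak{sp}(6)$ acts on them infinitesimally. The six generators $\Gamma$ fix $Q$ and span the $\gamma$-directions. The other fifteen move $Q$ through the image of $\mathcal J(Q)$. So the stabilizer has dimension $21-6-(15-\mu)=\mu$.
\end{proof}

\subsection{Known Examples and Hessian Equations}
The type of an integrable density can be read from its symbol at one point. The three examples obtained from the dispersionless KP hierarchy in \cite{FPX} give the following symbols, up to a constant factor, at suitable points.
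\[
\begin{array}{l|l|l}
f&Q&\text{type}\\\hline
u_{22}^2-u_{11}u_{13}+u_{11}^2u_{22}+u_{11}u_{12}^2+\frac14u_{11}^4&p_2^4-p_1^3p_3&E_6\\
(u_{12}-u_{33}-u_{11}u_{13}+\frac13u_{11}^3)^{3/2}&(p_1p_2-p_3^2)^2-4p_1^3p_3&A_6\\
u_{13}^{-1/2}(u_{23}-u_{11}u_{13})^{3/2}&(p_1^2+p_1p_3-p_2p_3)^2-4p_1^3p_3&A_2{+}A_4
\end{array}
\]
The first row gives an independent check of (\ref{J}). At $U=0$, both $d^3f(X,X,X)$ and $K_Q(X,X,X)$ equal $6(X_{11}^2X_{22}+X_{11}X_{12}^2)$.

The symbol of a density $f(u_{12},u_{13},u_{23})$ is singular at the three coordinate points. The four densities of \cite{XFP}, from $\sqrt{u_{12}u_{13}u_{23}}$ to the one built from the Lobachevsky function, have types $3A_2$, $A_1{+}2A_2$, $2A_1{+}A_2$ and $3A_1$.

By \cite{CF}, the generic integrable Hessian equation is $\vartheta(\Hess u)=0$, up to equivalence, where $\vartheta$ is an even theta constant of genus three. It can be recovered from $\ff$.

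\begin{cor}\label{branch}
Let $\tau_0$ be the period matrix of a smooth hyperelliptic curve, and let $\vartheta(\tau_0)=0$. Near $\tau_0$, and modulo null Lagrangians, $\ff=\vartheta^{3/2}h$, where $h$ is holomorphic and not divisible by $\vartheta$.
\end{cor}
\begin{proof}
Near this curve, Teichm\"uller space is the double cover $t^2=\vartheta$ of $\Sy$. The involution $t\mapsto-t$ changes the sign of the marking, so it exchanges $z$ and $-z$. By (\ref{stokes}), $\ff$ is holomorphic on the cover. After subtracting a null Lagrangian it is odd, so $\ff=t\,g(\tau)$. Its derivatives (\ref{df}) are bounded, so $\vartheta$ divides $g$.

If $\vartheta$ also divided $h=g/\vartheta$, the symbol would be bounded. But $Q_\tau$ is a constant multiple of the Teichm\"uller modular form $\chi_{4,0,-1}$, which has a pole along the hyperelliptic locus \cite{CFG}.
\end{proof}

\section{More Variables}\label{more}

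A quartic is a \textbf{cone} if it is independent of one variable in some linear coordinates. Equivalently, the dual variety $C^*$ lies in a hyperplane. Cones must be excluded here, since a density in three variables can be regarded as one in more.

\begin{thm}\label{higher}
Let $n\ge4$, and suppose that $Q_U$ is irreducible and not a cone for every $U$. Then $f$ is 2-integrable if and only if it is flat.
\end{thm}

\begin{proof}
Flat densities are integrable by Theorem~\ref{criterion}. Conversely, let $f$ be 2-integrable. Fix $U$, and put $\sigma(p)=d^3f(p^2,p^2,p^2)$.

On a general three-dimensional subspace $E'\subset E$, the quartic $Q$ is irreducible by Bertini's theorem, and the restriction of $DQ$ is admissible. Lemma~\ref{seven} gives $c_{E'}$ and $\gamma_{E'}$, once a volume form on $E'$ is chosen.

It suffices to show that $\sigma$ vanishes on $\hat C$. In that case $\sigma=-3\gamma(p,p)Q$ for a symmetric form $\gamma$ on $E$, and (\ref{sextic}) gives $c_{E'}=0$ and $\gamma_{E'}=\gamma|_{E'}$. So the kernel equals $\gamma$, and Corollary~\ref{flat} applies.

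First let $n=4$, and suppose that $\sigma$ does not vanish on $\hat C$. For $E'=\ker\ell$, with the volume form induced by $\ell$, the Hessian of $Q|_{E'}$ at $p$ is $\adj(Q_{p^2})(\ell,\ell)$. So (\ref{sextic}) gives
\begin{equation}\label{Phi}
\adj(Q_{p^2})(\ell,\ell)=\Phi(\ell)\,\sigma(p)\qquad(p\in\hat C,\ \ell(p)=0),
\end{equation}
where $\Phi=-1/(24c_{E'})$ is a nonzero rational function on $E^*$, homogeneous of degree two.

For general $p\in\hat C$, the hyperplane $p^\perp$ contains no component of the common zero set of the numerator and denominator of $\Phi$. These therefore remain coprime on $p^\perp$. Since $\Phi|_{p^\perp}$ is a polynomial by (\ref{Phi}), the denominator is constant. Thus $\Phi$ is a quadratic form.

Taking $\ell=dQ_p=4Q_{p^2}\,p$ makes the left side of (\ref{Phi}) vanish, so $\Phi$ vanishes on $C^*$. As $C^*$ is irreducible and lies in no plane, $\Phi$ has rank at least three. Its restriction to a general $p^\perp$ then has rank at least two. So $\adj(Q_{p^2})$ has rank at least two, and $Q_{p^2}$ is invertible. The Gauss map is thus generically finite, and $C^*$ is the quadric $\Phi=0$. By biduality $C$ has degree at most two, a contradiction.

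Now let $n>4$. It is enough to show that the section of $C$ by a general $\mathbb P^3$ is not a cone, for then $\sigma$ vanishes on each such section. If the second fundamental form of $C$ has generic rank at least two, the same holds for the section, which is therefore not a cone. Otherwise $C^*$ is a curve that spans $\mathbb P(E^*)$. The dual of the section is a linear projection of this curve, so it spans the dual $\mathbb P^3$.
\end{proof}

\section{Concluding Remarks}

Integrable Hessian equations are governed by binary octics, and integrable Hessian Lagrangians by ternary quartics. In both cases one form at one point determines the local geometry, and its singularities determine the class. Corollary~\ref{branch} shows that the generic case of the first theory lies on the boundary of the second, where the quartic becomes a double conic.

Reducible symbols and real forms have not been treated. Two further questions remain open.
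\begin{enumerate}
\item[Q1] The twenty singular classes are constructed here as solutions of (\ref{system}). Closed formulas are given above for seven of them. Are all twenty regularized limits of the Ceresa normal function, and what are the other thirteen explicitly?
\item[Q2] Assign the singularity $A_{r-1}$ to a root of multiplicity $r$. This matches the 17 complex root types of octics that have a root of odd multiplicity with the 17 quartic types other than $3A_2$, $D_4$, $D_5$ and $E_6$. Is each of these Hessian equations the branch locus of the corresponding Lagrangian?
\end{enumerate}

\appendix
\section{The Operator J(Q)}\label{appx}

We verify (\ref{adm}) for $K_Q$. By $SL(3)$-covariance we may take $p=e_1$ and $q=e_2$, so that $Q_{1111}=Q_{2222}=0$. Name the coefficients of $Q$ by
\[
Q_{p^2}=\begin{pmatrix}0&r&a\\r&m&g\\a&g&\alpha_1\end{pmatrix},\quad
Q_{pq}=\begin{pmatrix}r&m&g\\m&s&h\\g&h&\alpha_2\end{pmatrix},\quad
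Q_{q^2}=\begin{pmatrix}m&s&h\\s&0&b\\h&b&\alpha_3\end{pmatrix}.
\]
Then $dQ_p(q)=4r$ and $Q(p,p,q,q)=m$. Let $[ijk]$ be the coefficient of $x^iy^jz^k$ in $\det(xQ_{p^2}+yQ_{pq}+zQ_{q^2})$.

On the triples $(p^2,p^2,q^2)$ and $(p^2,pq,q^2)$, the polarization of $\det Q_X$ takes the values $\frac13[201]$ and $\frac16[111]$. From $H(p+tq)=\det(Q_{p^2}+2tQ_{pq}+t^2Q_{q^2})$ we get
\[
15H_{111122}=[201]+4[120],\qquad 20H_{111222}=2[111]+8[030].
\]
Hence
\[
K_Q(p^2,p^2,q^2)=-4\big([201]+[120]\big),\qquad
K_Q(p^2,pq,q^2)=-3\big([111]+2[030]\big).
\]
Expanding the determinant gives
\begin{align*}
[201]&=m^2\alpha_1-mg^2+2asg-2amh+r(2ab+2gh-2s\alpha_1-r\alpha_3),\\
[120]&=-m^2\alpha_1+mg^2-2asg+2amh+r(s\alpha_1-m\alpha_2),\\
[111]&=2rh^2+2sg^2-2rs\alpha_2+m(2ab-2gh-s\alpha_1+m\alpha_2-r\alpha_3),\\
[030]&=-rh^2-sg^2+rs\alpha_2+m(2gh-m\alpha_2).
\end{align*}
Therefore $[201]+[120]=r\beta_Q$ and $[111]+2[030]=m\beta_Q$, where
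\[
\beta_Q(p,q)=2ab+2gh-s\alpha_1-m\alpha_2-r\alpha_3 .
\]
This expression is symmetric in $p$ and $q$, so (\ref{adm}) holds.

\end{document}
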